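\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Scattering for the 't Hooft--Polyakov monopole]{Generalized Strichartz estimates and scattering for the 't Hooft--Polyakov monopole with a massive Higgs field}
\author{Claude}
\date{Autonomous unpublished manuscript}

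\begin{abstract}
We prove that, for every sufficiently small positive Higgs self-coupling, the 't Hooft--Polyakov monopole is asymptotically stable in the hedgehog class: small finite energy perturbations scatter, in the energy norm, to two free Klein--Gordon waves. The linearized operator is a two-channel system with a critical attractive potential. We show that it has no eigenvalues, bound its generalized eigenfunctions uniformly across both mass thresholds, and deduce generalized Strichartz estimates through a Hankel-type transform, following the method of Cacciafesta, Danesi and S\'er\'e for the massive Dirac equation. An explicit normal form handles the quadratic terms. We know of no earlier decay result for the monopole at positive coupling, even for the linearized equation.
\end{abstract}

\maketitle

\section{Introduction}

The magnetic monopole of 't Hooft and Polyakov \cite{tH,Pol} is a static solution of the $SU(2)$ Yang--Mills--Higgs equations, and one of the basic examples of a topological soliton in three dimensions. A natural question about its dynamics is whether a slightly disturbed monopole returns to rest by radiating its excess energy.

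Global existence in the monopole sector was proved in \cite{BO}. When the Higgs self-coupling $\lambda$ vanishes, the monopole is explicit and minimizes the energy \cite{PS,Bog}, and the slow motion of monopoles is described in \cite{Stu}. The return to rest has been studied mainly by numerical and formal methods. For $\lambda=0$, Fodor and R\'acz \cite{FR} observed very long-lived oscillations, which Forg\'acs and Volkov \cite{FV} attributed to an infinite sequence of resonances. For $\lambda>0$ the linearized operator was examined numerically by Baacke \cite{Baa} and by Russell and Schroers \cite{RS}; the latter found evidence that the resonances persist. Asymptotic stability has recently been proved for the degree-one vortex of the planar abelian model \cite{LPPSS}. For the monopole with $\lambda>0$, as far as we know, even linear decay has remained open.

Here we prove nonlinear asymptotic stability, with scattering, for small $\lambda>0$ and hedgehog perturbations. The starting point is the method used in \cite{CDS} for massive Dirac equations with critical potentials, which builds on \cite{CS,CSZ}. One writes the flow by means of a transform made of generalized eigenfunctions, bounds these pointwise and uniformly in the energy, and obtains space-time estimates by Fourier analysis in the time variable. No pointwise dispersive estimate is needed, and no derivative is ever taken with respect to the energy. This last feature makes the method suitable in the presence of infinitely many narrow resonances.

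\medskip

The model has the Lagrangian
\[
-\tfrac14F^a_{\mu\nu}F^{a\mu\nu}+\tfrac12D_\mu\varphi^aD^\mu\varphi^a-\tfrac\lambda4(|\varphi|^2-1)^2
\]
on $\R^{1+3}$, with $\varphi$ in the adjoint representation. We work in the \emph{hedgehog class}
\[
A^a_0=0,\qquad A^a_i=\varepsilon_{aik}\frac{x_k}{r^2}\big(1-w(t,r)\big),\qquad \varphi^a=\frac{x_a}{r}\phi(t,r),\qquad r=|x|,
\]
in which the field equations become (see e.g.\ \cite{FV})
\begin{equation}\label{YMH}
\begin{cases}
w_{tt}-w_{rr}+r^{-2}(w^2-1)w+\phi^2w=0,\\
\phi_{tt}-\phi_{rr}-2r^{-1}\phi_r+2r^{-2}w^2\phi+\lambda(\phi^2-1)\phi=0.
\end{cases}
\end{equation}

\subsection{Preliminaries: the monopole and the linearized operator}
The static energy is
\[
\mathcal E_\lambda(w,\phi)=\int_0^\infty\Big[w'^2+\frac{(1-w^2)^2}{2r^2}+\frac{r^2}2\phi'^2+w^2\phi^2+\frac\lambda4r^2(1-\phi^2)^2\Big]dr .
\]
We use the following classical result \cite{TFS,Raw}, see also \cite{JT}. For $\lambda>0$, the functional $\mathcal E_\lambda$ has a minimizer $(W,\Phi)$ among pairs with $w(0)=1$ and $\phi(\infty)=1$, such that $0\le W,\Phi\le1$. The corresponding fields are smooth on $\R^3$, so that $W=1+O(r^2)$ and $\Phi=O(r)$ at the origin. By \emph{the monopole} we mean any such minimizer. For $\lambda=0$ the monopole is
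\begin{equation}\label{BPS}
W_0=\frac r{\sinh r},\qquad \Phi_0=\coth r-\frac1r .
\end{equation}

We write
\[
w=W+rU_1,\qquad \phi=\Phi+\sqrt2\,U_2,
\]
and regard $U=(U_1,U_2)$ as a radial function on $\R^3$. The two masses are $\mu_1=1$ and $\mu_2=m:=\sqrt{2\lambda}$, and we set $\bM=\operatorname{diag}(\mu_1^2,\mu_2^2)$. Then \eqref{YMH} reads
\begin{equation}\label{NL}
\partial_t^2U+\cL U=\cN(U),\qquad \cL=-\Delta+\bM+V,\qquad V=\begin{pmatrix}V_1&c\\c&V_2\end{pmatrix},
\end{equation}
where
\begin{equation}\label{pot}
V_1=\Phi^2-1+\frac{3W^2-1}{r^2},\qquad V_2=\frac{2W^2}{r^2}-3\lambda(1-\Phi^2),\qquad c=\frac{2\sqrt2\,W\Phi}r,
\end{equation}
and
\begin{equation}\label{nonlin}
\begin{split}
\cN_1&=-2\sqrt2\,\Phi U_1U_2-\frac Wr(3U_1^2+2U_2^2)-U_1^3-2U_1U_2^2,\\
\cN_2&=-\sqrt2\,\Phi(U_1^2+3\lambda U_2^2)-\frac{4W}rU_1U_2-2U_1^2U_2-2\lambda U_2^3 .
\end{split}
\end{equation}
The potential is critical at both ends: $V\sim2r^{-2}I$ at the origin and $V_1\sim-r^{-2}$ at infinity.

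\subsection{Main results}

{\bf Functional setting and notations.} The energy space is
\[
\cH=H^1_{rad}(\R^3;\R^2)\times L^2_{rad}(\R^3;\R^2),
\]
and $U[t]=(U(t),\partial_tU(t))$. By Hardy's inequality, $\|U[t]\|_\cH$ is equivalent to the $H^1\times L^2$ norm of the perturbation of $(A,\varphi)$. The operator $\cL$ is defined by its quadratic form on $H^1_{rad}$. We set
\[
\Lambda=(1-\Delta)^{-1},\qquad \|h\|_Y=\|h\|_{L^\infty(\R^3)}+\|\nabla h\|_{L^4(\R^3)},
\]
and note that $H^{7/4}\subset Y$. A pair $(p,q)$ is \emph{admissible} if $(p,q)=(\infty,2)$, or if
\begin{equation}\label{range}
2\le p,q\le\infty,\qquad \frac2p+\frac3q<\frac32,\qquad \frac1p+\frac3q\ge\frac12 .
\end{equation}

We begin with the linearized equation.

\begin{theorem}[Strichartz estimates for the linearized flow]\label{thmlin}
There is $\lambda_0\in(0,\frac12)$ such that the following holds for $0<\lambda\le\lambda_0$. The spectrum of $\cL$ on radial functions is $[2\lambda,\infty)$ and is purely absolutely continuous. Every solution of $\partial_t^2U+\cL U=0$ with $U[0]\in\cH$ satisfies
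\begin{equation}\label{str1}
\|U\|_{L^p_tL^q_x}\le C\|U[0]\|_\cH
\end{equation}
for all admissible $(p,q)$, and
\begin{equation}\label{str2}
\|\Lambda U\|_{L^2_tY}+\|\Lambda\partial_tU\|_{L^2_tY}\le C\|U[0]\|_\cH .
\end{equation}
The constants depend only on the monopole and on $(p,q)$.
\end{theorem}

Our main result concerns the full system.

\begin{theorem}[Asymptotic stability and scattering]\label{thmmain}
Let $0<\lambda\le\lambda_0$. There is $\varepsilon>0$ such that, for all data with $\|U[0]\|_\cH\le\varepsilon$, equation \eqref{NL} has a unique solution with $U[\cdot]\in C(\R;\cH)$ and $U\in L^2_{loc}(\R;L^\infty)$. It satisfies
\[
\sup_{t\in\R}\|U[t]\|_\cH+\|U\|_{L^p_tL^q_x}\le C\|U[0]\|_\cH
\]
for all admissible $(p,q)$. Moreover, there are finite energy solutions $U^\pm$ of the free system $(\partial_t^2-\Delta+\bM)U^\pm=0$ such that
\[
\lim_{t\to\pm\infty}\|U[t]-U^\pm[t]\|_\cH=0 .
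\]
In particular, the perturbation tends to zero in $H^1\times L^2$ on bounded sets, and in $L^q(\R^3)$ for $2<q\le6$.
\end{theorem}

\begin{remark}
The main obstacle is the tail $-r^{-2}$ of $V_1$, which lies below the Hardy threshold $-\frac14r^{-2}$. As observed in \cite{RS}, the first channel taken alone has infinitely many eigenvalues accumulating at $1$. In the analogous situation for the Dirac--Coulomb operator, the corresponding side of the spectrum is excluded in \cite{CDS}. We cannot exclude any energy, and our eigenfunctions are not explicit. The new ingredient is Proposition \ref{key}, which rests on a monotonicity formula: uniformly in $E\in[0,4]$, a generalized eigenfunction is controlled near the core by the amplitude at infinity of its Higgs component alone. Thus the coupling destroys all these eigenvalues, with uniform bounds. No spectral hypothesis or numerical computation is used.
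\end{remark}

\begin{remark}
The theorems are limited to the hedgehog class and to small $\lambda$. The constant $\lambda_0$ comes from a compactness argument and is not explicit. Smallness is used only in Proposition \ref{key}, and both theorems hold for any $\lambda\in(0,\frac12)$ for which its conclusion is true. Some restriction is necessary in Theorem \ref{thmlin}: for $\lambda\ge\frac12$ the essential spectrum starts at $1$, and the min-max principle gives infinitely many eigenvalues below it. We leave nonlinear stability open in that regime.
\end{remark}

\begin{remark}
Although $\lambda$ is small, the evolution is not a perturbation of the one at $\lambda=0$. There the Higgs field is massless, the energy space is different, and $V_1\sim-2/r$ is long range. We use the solution \eqref{BPS} only in arguments about ordinary differential equations, and we neither use nor claim any result on the evolution at $\lambda=0$.
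\end{remark}

\begin{remark}
Normal forms for quadratic Klein--Gordon equations go back to Shatah \cite{Sha}, and explicit ones to Kosecki \cite{Kos}. Their combination with radial Strichartz estimates is due to Guo and Nakanishi \cite{GN}. For small data scattering without potentials and without weights, see \cite{Sch,GS}. In the free case, endpoint $L^2_tL^\infty_x$ estimates under angular restrictions are in \cite{MNNO}, and improved radial estimates such as our $L^2_tL^4_x$ bound are in \cite{GW}. We prove the versions that we need.
\end{remark}

{\bf Plan of the paper.} Section \ref{seclin} constructs the transform and proves Theorem \ref{thmlin}. Section \ref{secnl} proves Theorem \ref{thmmain}. The estimates on the monopole and on the generalized eigenfunctions, including the monotonicity formula, are proved in the appendix.

\section{The linearized flow: proof of Theorem \ref{thmlin}}\label{seclin}

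In this section and the next we fix $0<\lambda\le\lambda_0$, with $\lambda_0$ given by Proposition \ref{key}, and constants may depend on the monopole. By Lemma \ref{profile} and the behaviour of $(W,\Phi)$ at the origin,
\begin{equation}\label{Vprop}
\begin{gathered}
|V|\lesssim r^{-2}\ \text{ on }(0,\infty),\qquad V-2r^{-2}I\ \text{ is bounded on }(0,1],\\
V_1+r^{-2}\text{ and }V_2\text{ decay exponentially},\qquad c\lesssim_\theta e^{-\theta r}\ \text{ for all }\theta<1 .
\end{gathered}
\end{equation}

\subsection{Spectral theory}\label{spec}
Multiplication by $r$ conjugates $\cL$ to
\[
L=-\partial_r^2+\bM+V\qquad\text{on }L^2((0,\infty);\C^2),
\]
with form domain $H^1_0$. This is the second variation of $\mathcal E_\lambda$ at a minimizer, so $L\ge0$. By Weyl's theorem its essential spectrum is $[m^2,\infty)$. The construction below is the usual one in multichannel scattering theory \cite{New}.

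For $\Im z\ge0$ let $k_j=\sqrt{z-\mu_j^2}$, taken in the closed first quadrant. The equation $L\psi=z\psi$ reads
\begin{equation}\label{ode}
\psi_j''+k_j^2\psi_j=(V\psi)_j,\qquad j=1,2 .
\end{equation}
When $z=E$ is real, channel $j$ is called \emph{open} if $E>\mu_j^2$, and \emph{closed} otherwise.

At the origin, Volterra iteration based on $r^2$ and $r^{-1}$ gives a two-dimensional space of \emph{regular} solutions, with $\psi=O(r^2)$ and $\psi'=O(r)$, depending continuously on $z$. No other solution is square integrable near $0$. Let $z=\omega^2>0$ and $r_0=\min(1,2/\omega)$. After rescaling $(0,r_0)$ to $(0,1)$, the potential is $2r^{-2}I$ plus a uniformly bounded term. Hence regular solutions satisfy
\begin{equation}\label{origin}
|\psi(r)|+r|\psi'(r)|\lesssim(r/r_0)^2\big(|\psi(r_0)|+r_0|\psi'(r_0)|\big),\qquad r\le r_0 .
\end{equation}

Now let $z$ be close to a point $E>m^2$ with $E\ne1$. For $d\in\C^2$ we define the \emph{Jost solution} $f^d$ by
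\[
f^d_j(r)=d_je^{ik_jr}+\int_r^\infty\frac{\sin k_j(s-r)}{k_j}(Vf^d)_j(s)\,ds .
\]
Since $|\Im k_1-\Im k_2|<1$, \eqref{Vprop} shows that this is a Volterra system with integrable kernel for the unknowns $e^{-ik_jr}f^d_j$. So $f^d$ exists, is continuous in $z$, and is square integrable at infinity if $\Im z>0$.

For real $E>m^2$, $E\ne1$, let $n\in\{1,2\}$ be the number of open channels. The Jost solutions and their complex conjugates span a space of bounded solutions of dimension at least $2+n$. Let $\cS_E$ be the subspace of its regular elements, so that $\dim\cS_E\ge n$. Each $\psi\in\cS_E$ has the asymptotics
\[
\psi_j=a_j^+e^{ik_jr}+a_j^-e^{-ik_jr}+o(1),\qquad r\to\infty,
\]
which may be differentiated, with $a_j^\pm=0$ in a closed channel. The flux $\Im(\bar\psi\cdot\psi')$ is constant and vanishes at the origin. Therefore
\[
\|\psi\|_E^2:=\sum_{j\text{ open}}k_j|a_j^+|^2=\sum_{j\text{ open}}k_j|a_j^-|^2 .
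\]
If $\|\psi\|_E=0$, then $\psi=0$. For $E>1$ this holds because the four amplitudes determine the solution, and for $E<1$ it follows from Proposition \ref{key}. Consequently no nonzero Jost solution is regular, and $\psi\mapsto a^+$ is an isomorphism from $\cS_E$ to $\C^n$.

\begin{definition}
Let $\omega\in\Omega:=(m,\infty)\setminus\{1\}$ and $E=\omega^2$. If channel $l$ is open, let $\psi^l\in\cS_E$ be the solution with $a_j^+=k_l^{-1/2}\delta_{jl}$. Otherwise let $\psi^l=0$. We set
\[
\Psi^l(\omega,r)=\Big(\frac\omega{2\pi}\Big)^{1/2}\psi^l(r),\qquad \cP_lf(\omega)=\int_0^\infty\overline{\Psi^l(\omega,r)}\cdot f(r)\,dr,\qquad \cP=(\cP_1,\cP_2).
\]
\end{definition}

The functions $\Psi^l$ are continuous in $\omega\in\Omega$. The operator $\cP$ plays the role of the relativistic Hankel transform of \cite{CDS}.

\begin{proposition}\label{hankel}
The spectrum of $L$ is $[m^2,\infty)$ and is purely absolutely continuous. The map $\cP$ extends to an isometry from $L^2$ into $L^2(\Omega;\C^2)$, and $\|h(\sqrt L)f\|_2=\|h\cP f\|_2$ for Borel functions $h$. If $f$ has compact spectral support in $\Omega$ with respect to $\sqrt L$, then
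\begin{equation}\label{rep}
e^{it\sqrt L}f(r)=\sum_l\int_\Omega e^{it\omega}\Psi^l(\omega,r)\cP_lf(\omega)\,d\omega .
\end{equation}
\end{proposition}

\begin{proof}
Proposition \ref{key} excludes eigenvalues in $[0,4]$, thresholds included. For $E>4$ no nonzero solution tends to zero at infinity. Thus $L$ has no eigenvalues.

Let $f\in C_c^\infty(0,\infty)$, and let $z$ be as in the construction of $f^d$. The regular and the Jost solutions form complementary subspaces; for $\Im z>0$ this follows from self-adjointness. So $(L-z)v=f$ has a unique solution $v_z$ which is regular near $0$ and equals some $f^d$ near infinity. It is continuous in $z$, and equals $(L-z)^{-1}f$ if $\Im z>0$. At $z=E$, Green's formula gives
\[
\Im\int\bar f\cdot v_E=\sum_{j\text{ open}}k_j|d_j|^2,\qquad \int\overline{\psi^l}\cdot f=-2ik_l^{1/2}d_l\quad(l\text{ open}).
\]
By Stone's formula, away from the two thresholds the spectral measure of $f$ is
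\[
\frac1{4\pi}\sum_l\Big|\int\overline{\psi^l}\cdot f\Big|^2dE=|\cP f(\omega)|^2d\omega .
\]
The thresholds carry no mass. The assertions follow by polarization and density.
\end{proof}

Since $L\ge m^2$ and $V$ is bounded below, Hardy's inequality gives $\|L^{1/2}f\|_2\sim\|f\|_{H^1}$. In particular, the linearized flow is uniformly bounded on $\cH$.

The next proposition is proved in the appendix. Let $\Psi$ denote $\Psi^1$ or $\Psi^2$, and write
\begin{equation}\label{split}
\Psi_j=A_j^+e^{ik_jr}+A_j^-e^{-ik_jr}+\rho_j,\qquad A_j^\pm=(\omega/2\pi)^{1/2}a_j^\pm .
\end{equation}
In an open channel we have $|A_j^\pm|\le(\omega/k_j)^{1/2}$.

\begin{proposition}\label{bounds}
The following estimates hold uniformly in $\omega\in\Omega$.
\begin{enumerate}
\item If $\omega\ge2$ or $r\le1$, then $|\Psi|\lesssim\min(\omega r,1)^2$ and $|\Psi'|\lesssim\omega\min(\omega r,1)$.
\item If $\omega\le2$ and $r\ge1$, then $|\Psi_j|\lesssim(r^{-1}+\Re k_j)^{-1/2}$ and $|\Psi_j'|\lesssim(r^{-1}+\Re k_j)^{1/2}$.
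\item If $r\ge1$, then $|\rho'|+|\rho''|\lesssim\omega r^{-1/2}$.
\end{enumerate}
Moreover, $\|\rho\|_{H^1(0,\infty)}$ is bounded on compact subsets of $\Omega$.
\end{proposition}

\subsection{Generalized Strichartz estimates (proof of Theorem \ref{thmlin})}
We work on the intervals $I_R=[R,2R]$, $R\in2^\Z$, with the measure $dr$. The first part of the next lemma is the localized estimate of \cite{CDS}, with time exponent $2$. The second part uses the curvature of the dispersion relation.

\begin{lemma}\label{local}
Let $g\in L^2(d\omega)$ have compact support.
\begin{enumerate}
\item Suppose that $|H|\le A$ and $|\partial_rH|\le AK$ on $\operatorname{supp}g\times I_R$, where $K\gtrsim1/R$. Then, for $2\le q\le\infty$,
\[
\Big\|\int e^{it\omega}H(\omega,r)g(\omega)\,d\omega\Big\|_{L^2_tL^q(I_R)}\lesssim AR^{1/2}K^{1/2-1/q}\|g\|_2 .
\]
\item Let $\mu>0$, $k=\sqrt{\omega^2-\mu^2}$ and $R\ge1$. If $\omega>\mu$ and $k\sim N$ on $\operatorname{supp}g$, then
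\[
\Big\|\int e^{it\omega\pm ikr}g(\omega)\,d\omega\Big\|_{L^2_tL^4(I_R)}\lesssim_\mu R^{3/8}\langle N\rangle^{3/8}\|g\|_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts, call the integral $v$.

(1) By Plancherel's theorem in $t$, the $L^2_tL^2(I_R)$ norms of $v$ and $K^{-1}\partial_rv$ are $\lesssim AR^{1/2}\|g\|_2$. We conclude by H\"older's inequality in $t$ and the following inequality on $I_R$:
\[
\|v\|_q\lesssim\|v\|_2^{1/2+1/q}\big(\|\partial_rv\|_2+R^{-1}\|v\|_2\big)^{1/2-1/q}.
\]

(2) Let $\vartheta=N/\langle N\rangle$. For $k\sim N$ we have $\omega'(k)\sim\vartheta$, $\omega''(k)\sim\langle N\rangle^{-3}$ and $|\omega^{(n)}(k)|\lesssim\vartheta N^{1-n}$ for $n\geq1$. Take a real $\zeta\in C_c^\infty(0,\infty)$ with $\zeta(k/N)=1$ on the support of $g$, and set
\[
\mathcal K(t)=\sup_{|r|\le R}\Big|\int e^{it\omega(k)+ikr}\zeta(k/N)^2dk\Big| .
\]
Van der Corput's lemma gives $\mathcal K(t)\lesssim\langle N\rangle^{3/2}|t|^{-1/2}$. For $|t|\ge CR/\vartheta$, two integrations by parts give $\mathcal K(t)\lesssim N(1+N\vartheta|t|)^{-2}$. Hence $\|\mathcal K\|_{L^1}\lesssim\langle N\rangle^{3/2}R^{1/2}\vartheta^{-1}$.

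Since $\|g\omega'\|^2_{L^2(dk)}\sim\vartheta\|g\|_2^2$, the $TT^*$ argument and Young's inequality yield
\[
\|v\|_{L^2_tL^\infty(I_R)}\lesssim\langle N\rangle^{3/4}R^{1/4}\|g\|_2 .
\]
By Plancherel, $\|v\|_{L^2_tL^2(I_R)}\lesssim R^{1/2}\|g\|_2$. The claim is the geometric mean of these two bounds.
\end{proof}

Let $u=r^{-1}e^{it\sqrt L}f$, viewed as a function on $\R\times\R^3$. By density we may assume that \eqref{rep} holds. We treat each $l$ separately and write $g=\cP_lf$. The $L^q(\R^3)$ norm of $u$ on the shell $\{|x|\in I_R\}$ is comparable to $R^{-1+2/q}\|ru\|_{L^q(I_R)}$.

\medskip\noindent\emph{Step 1: we prove that}
\begin{equation}\label{s1}
\|u\|_{L^2_tL^q_x}\lesssim\|L^{1/2}f\|_2,\qquad 6<q\le\infty .
\end{equation}
First consider the region covered by Proposition \ref{bounds}(1). Split $g$ into pieces $g_N$ supported where $\omega\sim N\in2^\Z$. Apply Lemma \ref{local}(1) with $(A,K)=((NR)^2,1/R)$ if $NR\le1$, and with $(A,K)=(1,N)$ otherwise. The contribution of $g_N$ to the norm on the shell is at most a constant times
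\[
\min\big\{(NR)^{1+3/q},(NR)^{-1/2+2/q}\big\}\,N^{1-3/q}\|g_N\|_2 .
\]
The minimum is summable in $N$ and in $R$. Since $\ell^2\subset\ell^q$, Schur's test bounds the total contribution by $\|\omega^{1-3/q}g\|_2\lesssim\|\omega g\|_2$.

It remains to consider $\omega\le2$ and $R\ge1$. For the $j$-th component, split $g$ according to the dyadic size $K$ of $R^{-1}+\Re k_j$. There are $O(\log2R)$ pieces. By Proposition \ref{bounds}(2), Lemma \ref{local}(1) applies with $A\sim K^{-1/2}$. Each piece contributes at most
\[
CR^{-1/2+2/q}K^{-1/q}\|g\|_2\lesssim R^{-1/2+3/q}\|g\|_2 .
\]
The sum over all pieces and all $R\ge1$ converges because $q>6$.

\medskip\noindent\emph{Step 2: we prove that}
\begin{equation}\label{s2}
\|u\|_{L^2_tL^2(|x|\le2)}\lesssim\|f\|_2,\qquad \|\nabla u\|_{L^2_tL^4(|x|\ge1)}\lesssim\|Lf\|_2 .
\end{equation}
The first bound is Plancherel's theorem, since $|\Psi|\lesssim1$ for $r\le2$. For the second, \eqref{split} gives
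\[
r\,\partial_r(\Psi_j/r)=ik_j\big(A_j^+e^{ik_jr}-A_j^-e^{-ik_jr}\big)+\big(\rho_j'-\Psi_j/r\big).
\]
The last bracket and its $r$-derivative are $O(\omega r^{-1/2})$ for $r\ge1$. By Lemma \ref{local}(1) with $K=1$, this term contributes $O(R^{-1/2}\|\omega g\|_2)$ on each shell. Since $|k_jA_j^\pm|\le(\omega k_j)^{1/2}$ in an open channel, Lemma \ref{local}(2) bounds the contribution of the plane waves by
\[
CR^{-1/8}\sum_{N\in2^\Z}\langle N\rangle^{7/8}N^{1/2}\|g\|_{L^2(k_j\sim N)}\lesssim R^{-1/8}\|\omega^2g\|_2 .
\]
Summing over $R\ge1$ gives \eqref{s2}.

\medskip\noindent\emph{Step 3: we prove that}
\begin{equation}\label{s3}
\|\Lambda u\|_{L^2_tY}\lesssim\|f\|_2 .
\end{equation}
Fix a smooth radial $\chi$ with $\chi=0$ for $r\le1$ and $\chi=1$ for $r\ge2$. Let $\tilde u=r^{-1}e^{it\sqrt L}L^{-1}f$. Then $\cL\tilde u=u$, so
\[
u=(\bM-\Delta)(\chi\tilde u)+u^*,\qquad u^*=(1-\chi)u+[\Delta,\chi]\tilde u+\chi V\tilde u .
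\]
We have $\chi V\in L^2(\R^3)$. Hence \eqref{s1} and \eqref{s2} give
\[
\|\chi\tilde u\|_{L^2_tY}+\|u^*\|_{L^2_tL^2_x}\lesssim\|f\|_2 .
\]
Now $\Lambda(\bM-\Delta)=I+(\bM-I)\Lambda$ is bounded on $Y$, and $\Lambda$ maps $L^2$ into $H^2\subset Y$. This proves \eqref{s3}.

\medskip
A solution with data in $\cH$ is a sum of two terms $r^{-1}e^{\pm it\sqrt L}f_\pm$, with $\|L^{1/2}f_\pm\|_2\lesssim\|U[0]\|_\cH$. So \eqref{s3} gives \eqref{str2}. Estimate \eqref{str1} follows from \eqref{s1}, the bound in $L^\infty_t(L^2\cap L^6)$ and H\"older's inequality. Theorem \ref{thmlin} is proved.\qed

\section{The nonlinear flow}\label{secnl}

\subsection{Preliminaries}
Let $S(t)$ and $S_0(t)$ be the linearized flow and the free flow on $\cH$.

\begin{lemma}\label{linscat}
The strong limits of $S_0(-t)S(t)$ as $t\to\pm\infty$ exist on $\cH$.
\end{lemma}

\begin{proof}
Both flows are uniformly bounded, so it suffices to consider \eqref{rep} and its complex conjugate. Insert \eqref{split} into \eqref{rep}. The contribution of $\rho$ tends to zero in $H^1(0,\infty)$, by the Riemann--Lebesgue lemma for Bochner integrals.

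If $h\in L^2$ has compact support in $(\mu_j,\infty)$, then $\int e^{it\omega+ik_jr}h\,d\omega\to0$ in $H^1(0,\infty)$ as $t\to+\infty$. This follows by integration by parts for smooth $h$, and by Plancherel's theorem and density in general. We may therefore replace $A_j^+$ by $-A_j^-$, with an error that tends to zero. The result is a free solution vanishing at $r=0$. The time derivative is treated in the same way. For $t\to-\infty$ we exchange the roles of $A_j^\pm$.
\end{proof}

The only part of \eqref{nonlin} which is neither cubic nor localized is
\begin{equation}\label{Q}
Q(U)=-\sqrt2\,\big(2U_1U_2,\ U_1^2+3\lambda U_2^2\big).
\end{equation}
We shall trade it for products of two gradients, to which \eqref{str2} applies. Let $\alpha,\beta,\mu>0$ satisfy
\begin{equation}\label{triangle}
|\gamma|<\alpha\beta,\qquad\text{where }\gamma=\tfrac12(\mu^2-\alpha^2-\beta^2).
\end{equation}
Let $f,g\in C_tH^1\cap C^1_tL^2$ solve
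\[
(\partial_t^2-\Delta+\alpha^2)f=f^\sharp,\qquad(\partial_t^2-\Delta+\beta^2)g=g^\sharp,
\]
with $f^\sharp,g^\sharp\in C_tH^{-1}$. For $n\ge0$, let $f_n,\dot f_n,f^\sharp_n$ be the images of $f,\partial_tf,f^\sharp$ under $(\alpha^2-\Delta)^{-n}$. Define $g_n,\dot g_n,g_n^\sharp$ in the same way, using $\beta$. We set
\begin{align*}
B&=\frac12\sum_{n\ge1}\gamma^{2n-2}\big(\dot f_n\dot g_n-\gamma f_ng_n\big),\\
D&=-\frac12\sum_{n\ge1}\gamma^{2n-2}\big((f_{n-1}+\gamma f_n)\dot g_n+\dot f_n(g_{n-1}+\gamma g_n)\big),\\
\Gamma&=\sum_{n\ge1}\gamma^{2n-2}\big(\nabla\dot f_n\cdot\nabla\dot g_n-\gamma\nabla f_n\cdot\nabla g_n\big),\\
B^\sharp&=\frac12\sum_{n\ge1}\gamma^{2n-2}\big(f^\sharp_n\dot g_n+\dot f_ng^\sharp_n\big),\\
D^\sharp&=-\frac12\sum_{n\ge1}\gamma^{2n-2}\big((f_{n-1}+\gamma f_n)g^\sharp_n+f^\sharp_n(g_{n-1}+\gamma g_n)\big).
\end{align*}
The operator $(\alpha^2-\Delta)^{-1}$ is convolution with a positive function of integral $\alpha^{-2}$. Also, $(1-\Delta)(\alpha^2-\Delta)^{-1}$ is convolution with a finite measure. Hence, for each of the spaces $X=L^q,H^s,Y$,
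\begin{equation}\label{geom}
\|(\alpha^2-\Delta)^{-n}h\|_X\lesssim\alpha^{-2n}\|\Lambda h\|_X,\qquad n\ge1 .
\end{equation}
By \eqref{triangle}, all the series above converge geometrically.

\begin{lemma}\label{NF}
We have
\[
\partial_tB=D+B^\sharp,\qquad \partial_tD+(\mu^2-\Delta)B=fg-\Gamma+D^\sharp .
\]
\end{lemma}

\begin{proof}
For $n\ge1$ we have
\[
\partial_tf_n=\dot f_n,\quad \partial_t\dot f_n=-f_{n-1}+f_n^\sharp,\quad \Delta f_n=\alpha^2f_n-f_{n-1},\quad \Delta\dot f_n=\alpha^2\dot f_n-\dot f_{n-1},
\]
and likewise for $g$. This gives the first identity. It also shows that the sources contribute $D^\sharp$ to the second one. By the Leibniz rule, the remaining part of the $n$-th term of $\partial_tD+(\mu^2-\Delta)B$ is
\[
\gamma^{2n-2}\Big(f_{n-1}g_{n-1}-\gamma^2f_ng_n-\nabla\dot f_n\cdot\nabla\dot g_n+\gamma\nabla f_n\cdot\nabla g_n\Big).
\]
The first two terms telescope to $fg$.
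\end{proof}

For the three monomials in \eqref{Q}, the triples $(\alpha,\beta,\mu)$ are $(1,m,1)$, $(1,1,m)$ and $(m,m,m)$. Each satisfies \eqref{triangle}, because $0<m<2$.

\subsection{Scattering (proof of Theorem \ref{thmmain})}
By the Hardy and Sobolev inequalities, on bounded sets of $H^1$ we have
\begin{equation}\label{lip}
\|\cN(U)-\cN(\tilde U)\|_2\lesssim\big(\|U\|_\infty+\|\tilde U\|_\infty\big)\|U-\tilde U\|_{H^1}.
\end{equation}
Integrating over $[0,T]$ gains a factor $T^{1/2}$ against the $L^2_tL^\infty_x$ norm. So \eqref{str1} with $(p,q)=(2,\infty)$ and the contraction principle give a unique local solution in the stated class. It can be continued as long as $\|U[t]\|_\cH$ stays bounded. By time reversal we need only consider $t\ge0$. Set
\[
e(t)=\|U[t]\|_\cH,\qquad s_0(t)=\|\Lambda U\|_Y+\|\Lambda\partial_tU\|_Y,\qquad s(t)=\|U\|_\infty+s_0(t),
\]
and note that $s_0\lesssim e$. Suppose that $e\le1$ on $[0,T]$.

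\medskip\noindent\emph{Step 1: bounds on the normal form.}
We view \eqref{NL} as a free system with source $U^\sharp=\cN(U)-VU$. Since $|x|^{-2}\in L^{6/5}+L^2$, \eqref{Vprop} and \eqref{lip} give
\[
\|\Lambda U^\sharp\|_{H^1}=\|U^\sharp\|_{H^{-1}}\lesssim\|U\|_\infty\le s .
\]
Apply Lemma \ref{NF} to each monomial of \eqref{Q}, and add the results with the coefficients of \eqref{Q}. We obtain $\R^2$-valued functions, denoted by the same letters, such that
\[
\partial_tB=D+B^\sharp,\qquad \partial_tD+(\bM-\Delta)B=Q(U)-\Gamma+D^\sharp .
\]
The space $Y$ is an algebra, and $\|h_1h_2\|_{H^1}\lesssim\|h_1\|_{H^1}\|h_2\|_Y$ because $H^1\subset L^4$. Together with \eqref{geom}, this gives at each time
\begin{gather}
\|B\|_{H^1}+\|B\|_\infty+\|D\|_2\lesssim e\,s_0,\label{b1}\\
\|B\|_Y+\|\Gamma\|_2+\|B^\sharp\|_{H^1}+\|D^\sharp\|_2\lesssim s^2 .\label{b2}
\end{gather}
For $\Gamma$ we put both gradients in $L^4$. For $B^\sharp$ and $D^\sharp$ we put the factor containing the source in $H^1$, and the other factor in $Y$ and in $L^\infty$ respectively.

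\medskip\noindent\emph{Step 2: the a priori estimate.}
With $\chi$ as before, let
\[
Z=(Z_0,Z_1)=U[t]-\chi\,(B,D).
\]
Then
\begin{align*}
\partial_tZ_0-Z_1&=-\chi B^\sharp,\\
\partial_tZ_1+\cL Z_0&=\big(\cN(U)-\chi Q(U)\big)+\chi(\Gamma-D^\sharp)+[\Delta,\chi]B-\chi VB .
\end{align*}
The functions $W/r$, $1-\Phi$, $1-\chi$ and $\chi V$ belong to $L^2(\R^3)$. Hence \eqref{nonlin} gives
\[
\|\cN(U)-\chi Q(U)\|_2\lesssim\|U\|_\infty^2(1+\|U\|_2)\lesssim s^2 .
\]
By \eqref{b2}, the whole right-hand side of the system is $O(s^2)$ in $\cH$.

Let $X(T)=\|e\|_{L^\infty(0,T)}+\|s\|_{L^2(0,T)}$. Duhamel's formula, Minkowski's inequality and Theorem \ref{thmlin} show that, on $[0,T]$,
\[
\|Z\|_{L^\infty_t\cH}+\|Z_0\|_{L^2_tL^\infty_x}+\|\Lambda Z_0\|_{L^2_tY}+\|\Lambda Z_1\|_{L^2_tY}\lesssim e(0)+X(T)^2 .
\]
By \eqref{b1} and the boundedness of $\Lambda:L^2\to Y$, the same norms of $\chi(B,D)$ are $O(X(T)^2)$. Therefore
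\[
X(T)\lesssim e(0)+X(T)^2 .
\]
The function $X$ is continuous and $X(0)=e(0)$. For small $\varepsilon$, the solution is thus global and $X(\infty)\lesssim e(0)$. Applying \eqref{str1} to the Duhamel formula for $Z$ bounds $Z_0$ in $L^2_tL^q_x$ for $q>6$, and \eqref{b1} does the same for $B$. H\"older's inequality then gives all the admissible norms of $U$.

\medskip\noindent\emph{Step 3: the limit $t\to\infty$.}
The source in the equation for $Z$ belongs to $L^1_t\cH$. So $S(-t)Z(t)$ converges in $\cH$.

The functions $\Lambda U$ and $\Lambda\partial_tU$ are bounded in $H^2$. By \eqref{NL}, they are uniformly Lipschitz in time with values in $H^1$. Hence they are uniformly continuous with values in $H^{7/4}\subset Y$. Since $s_0\in L^2(0,\infty)$, it follows that $s_0(t)\to0$. By \eqref{b1}, $U[t]-Z(t)\to0$ in $\cH$.

Thus $U$ is asymptotic to a solution of the linearized equation, and by Lemma \ref{linscat} to a free solution. The last assertion of the theorem is a standard property of free Klein--Gordon waves.\qed

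\appendix
\section{Auxiliary estimates}

We use the maximum principle in the following form. Suppose that $-h''+Ph\le0$ on $[R,\infty)$, where $\inf P>0$. If $h(R)\le0$ and $h$ grows at most polynomially, then $h\le0$.

\subsection{Estimates on the monopole}

\begin{lemma}\label{profile}
Let $\theta\in(0,1)$. With constants independent of $\lambda\in(0,\frac12)$ and of the choice of minimizer,
\[
1-W\lesssim\sqrt r,\qquad W\lesssim_\theta e^{-\theta r},\qquad 1-\Phi\lesssim r^{-1}e^{-\sqrt\lambda\,r}.
\]
As $\lambda\to0$, $(W,\Phi)\to(W_0,\Phi_0)$ locally uniformly on $(0,\infty)$.
\end{lemma}

\begin{proof}
We have $\mathcal E_0(W_0,\Phi_0)=1$. Cutting off $1-\Phi_0$ at $r\sim\lambda^{-1/2}$ gives a competitor, which shows that $\mathcal E_\lambda(W,\Phi)\le1+C\sqrt\lambda$. By Cauchy--Schwarz, $1-W\lesssim r^{1/2}$ and $1-\Phi\lesssim r^{-1/2}$. Hence $W''\ge\theta^2W$ beyond a radius independent of $\lambda$, and the maximum principle gives the decay of $W$.

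The function $h=r(1-\Phi)\in[0,r]$ solves
\[
-h''+\lambda\Phi(1+\Phi)h=2W^2\Phi/r .
\]
Beyond a fixed radius we therefore have $-h''+\lambda h\le Ce^{-r}$. Comparison with a large multiple of $2e^{-\sqrt\lambda r}-e^{-r}$ gives the third bound.

Bogomolny's identity \cite{Bog} states that
\[
\mathcal E_0(W,\Phi)=1+\int_0^\infty\Big[(W'+\Phi W)^2+\frac12\Big(r\Phi'-\frac{1-W^2}r\Big)^2\Big]dr .
\]
The integral is thus $O(\sqrt\lambda)$. The profiles are bounded in $H^1_{loc}(0,\infty)$, so every sequence with $\lambda\to0$ has a locally uniformly convergent subsequence. Its limit solves $W'=-\Phi W$ and $r^2\Phi'=1-W^2$.

For this limit, $y=\Phi+1/r$ and $\eta=W/r$ satisfy $y'=-\eta^2$ and $\eta'=-y\eta$. So $y^2-\eta^2$ is constant, and the behaviour at infinity shows that it equals $1$. Then $y'=1-y^2$ with $y(0+)=\infty$. It follows that $y=\coth r$ and $\eta=1/\sinh r$.
\end{proof}

\subsection{A monotonicity formula and the uniform bound}
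From now on we write $\psi=(F,G)$.

\begin{lemma}\label{liouville}
Let $\lambda=0$ and $E\ge0$. Let $(F,G)$ be a real regular solution of \eqref{ode} such that, for large $r$,
\[
|F|+|F'|\lesssim e^{r/8},\qquad |G'|+\sqrt E\,|G|\lesssim e^{-r/4}.
\]
Then $F=G=0$.
\end{lemma}

\begin{proof}
Here $W=r/\sinh r$, and \eqref{pot} gives
\[
V_2=\frac2{\sinh^2r},\qquad 1+V_1-V_2=\frac{W''}W,\qquad c=-\frac{2\sqrt2\,W'}r .
\]
Set
\[
I_1=r\big(G'^2+(E-V_2)G^2\big),\qquad I_2=W(FG'-F'G)+W'FG .
\]
From $F''=(1+V_1-E)F+cG$ and $G''=(V_2-E)G+cF$ we get
\begin{align*}
I_1'&=G'^2+EG^2-(rV_2)'G^2+2rc\,FG',\\
I_2'&=Wc\,(F^2-G^2)+2W'FG' .
\end{align*}
The mixed terms cancel in $I_1'+2\sqrt2I_2'$. We also have
\[
2\sqrt2\,Wc=\frac{8(r\coth r-1)}{\sinh^2r},\qquad (rV_2)'=\frac{2-4r\coth r}{\sinh^2r}.
\]
Therefore $J=I_1+2\sqrt2I_2-G^2/\sinh r$ satisfies
\begin{equation}\label{mono}
J'=\Big(G'-\frac G{\sinh r}\Big)^2+EG^2+\frac{5+\cosh r-4r\coth r}{\sinh^2r}\,G^2+\frac{8(r\coth r-1)}{\sinh^2r}\,F^2 .
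\end{equation}
The last coefficient is positive. So is the one before it, because
\begin{align*}
(5+\cosh r)\sinh r-4r\cosh r&=\sum_{n\ge0}\frac{4^n+1-8n}{(2n+1)!}r^{2n+1}\\
&\ge r\Big(2-\frac{r^2}2+\frac{41}{5040}r^6\Big)>0 .
\end{align*}
In the last step we used $\frac{41}{5040}>\frac1{125}$ and the inequality $1+1+\frac{r^6}{125}\ge\frac35r^2$ between arithmetic and geometric means.

Regularity gives $J(0+)=0$. The assumptions at infinity imply that $G$ is bounded and that $J(\infty)=0$. By \eqref{mono}, $F=G=0$.
\end{proof}

\begin{proposition}\label{key}
There are $\lambda_0\in(0,\frac12)$ and $C>0$ with the following property. Let $0<\lambda\le\lambda_0$ and $E\in[0,4]$, and let $\psi=(F,G)$ be a real, bounded, regular solution of \eqref{ode}. Then
\[
|\psi(1)|+|\psi'(1)|+\sup_{r\ge1}|G'-ik_2G|\le C\,\mathsf A,\qquad\text{where }\mathsf A=\limsup_{r\to\infty}|G'-ik_2G| .
\]
\end{proposition}

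\begin{proof}
In this proof the constants are independent of $\lambda$ and $E$. By Lemma \ref{profile}, for $r\ge1$,
\begin{equation}\label{unif}
|V_1|\lesssim r^{-1},\qquad c\lesssim r^{-1}e^{-r/2},\qquad \int_r^\infty s|V_2(s)|\,ds\lesssim e^{-r}+\sqrt\lambda .
\end{equation}
Let $\theta=1/20$, and take $R_0\ge1$ so large that $|V_1|\le\theta^2/2$ on $[R_0,\infty)$. We set
\[
\mathsf n=|\psi(R_0)|+|\psi'(R_0)|,\qquad \mathsf F=\sup_{r\ge R_0}e^{-r/8}|F|,\qquad \mathsf G=\sup_{r\ge R_0}|G|/r .
\]
Then $|cG|\lesssim\mathsf Ge^{-r/2}$ for $r\ge R_0$.

\smallskip\noindent\emph{Step 1: the first channel.} We claim that $\mathsf F\lesssim\mathsf n+\mathsf G$, with a constant independent of $R_0$.

If $E\le1-\theta^2$, then $1+V_1-E\ge\theta^2/2$. The maximum principle gives
\[
|F|\le|F(R_0)|+2\theta^{-2}\sup_{r\ge R_0}|cG| .
\]
If $E>1-\theta^2$, let $\sigma^2=\max(E-1,\theta^2)$ and $h=|F'+i\sigma F|$. Then
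\[
|h'|\le|F''+\sigma^2F|\le\tfrac52\theta^2|F|+|cG|\le\tfrac18h+|cG| ,
\]
and Gronwall's lemma proves the claim.

\smallskip\noindent\emph{Step 2: the second channel.} Let $y=G'-ik_2G$. Then
\[
(e^{ik_2r}y)'=e^{ik_2r}(V_2G+cF),\qquad (e^{-ik_2r}G)'=e^{-ik_2r}y .
\]
Recall that $\Im k_2\ge0$. We integrate the first identity from infinity and the second from $R_0$. Using \eqref{unif} and Step 1, we obtain for $r\ge R_0$
\[
|y(r)|\le\mathsf A+C(e^{-r/4}+\sqrt\lambda)(\mathsf n+\mathsf G),\qquad \mathsf G\le\mathsf n+\sup_{r\ge R_0}|y| .
\]
We now fix $R_0$ large and take $\lambda$ small, so that $\mathsf G$ can be absorbed. This gives
\begin{equation}\label{apriori}
\mathsf F+\mathsf G\lesssim\mathsf n+\mathsf A,\qquad |y(r)|\le\mathsf A+C(e^{-r/4}+\sqrt\lambda)(\mathsf n+\mathsf A)\quad(r\ge R_0).
\end{equation}

\smallskip\noindent\emph{Step 3: compactness.} By \eqref{apriori} and Gronwall's lemma on $[1,R_0]$, it suffices to show that $\mathsf n\lesssim\mathsf A$ for small $\lambda$. If this fails, there are $\lambda_\nu\to0$, $E_\nu\to E\in[0,4]$ and solutions $\psi_\nu$ with $\mathsf n_\nu=1$ and $\mathsf A_\nu\to0$. We may assume that their Cauchy data at $R_0$ converge. By Lemma \ref{profile}, $\psi_\nu$ converges in $C^1_{loc}(0,\infty)$ to a nonzero real solution $(F,G)$ of \eqref{ode} with $\lambda=0$.

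We check that the limit is regular. Since $1-W\lesssim\sqrt r$ and $c\le2\sqrt2/r$, there is $r_1>0$, independent of $\nu$, such that $V\ge4I$ on $(0,r_1]$. Hence
\[
\int_0^{r_1}|\psi_\nu'|^2\le\psi_\nu(r_1)\cdot\psi_\nu'(r_1)\le C .
\]
So the limit is bounded near the origin, and therefore regular.

Passing to the limit in \eqref{apriori} gives $|F|\lesssim e^{r/8}$ and $|G'-i\sqrt EG|\lesssim e^{-r/4}$. The equation then gives $|F'|\lesssim e^{r/8}$. This contradicts Lemma \ref{liouville}.
\end{proof}

\subsection{Estimates on the generalized eigenfunctions}
We prove Proposition \ref{bounds}. Constants may again depend on the monopole. Let $\psi=(F,G)\in\cS_E$ with $\|\psi\|_E=1$ and $E=\omega^2$, and set
\[
e_j=\psi_j-a_j^+e^{ik_jr}-a_j^-e^{-ik_jr}.
\]
Recall that $\Psi$ and $\rho$ are obtained from $\psi$ and $e$ on multiplying by $(\omega/2\pi)^{1/2}$. In an open channel,
\begin{equation}\label{var}
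\big(e^{\mp ik_jr}(\psi_j'\pm ik_j\psi_j)\big)'=e^{\mp ik_jr}(V\psi)_j ,
\end{equation}
and therefore
\begin{equation}\label{rem}
|e_j'|+k_j|e_j|\le2\int_r^\infty|(V\psi)_j|\,ds,\qquad e_j''=(V\psi)_j-k_j^2e_j .
\end{equation}

\medskip\noindent$\bullet$ {\bf Case $\omega\ge2$.}
Both channels are open and $k_j\sim\omega$. We have $\omega^{-1}\int_{1/\omega}^\infty|V|\lesssim1$. So \eqref{var} and Gronwall's lemma, applied from infinity, give
\[
|\psi'|+\omega|\psi|\lesssim\omega^{1/2},\qquad r\ge1/\omega .
\]
Together with \eqref{origin}, this proves (1). By \eqref{rem}, $|e'|+|e''|\lesssim\omega^{1/2}r^{-1}$ for $r\ge1$, which proves (3).

\medskip\noindent$\bullet$ {\bf Case $\omega\le2$.}
Apply Proposition \ref{key} to the real and imaginary parts of $\psi$, for which $\mathsf A\lesssim k_2^{1/2}$. We get
\[
|\psi(1)|+|\psi'(1)|+\sup_{r\ge1}\big(|G'|+k_2|G|\big)\lesssim k_2^{1/2}.
\]
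With \eqref{origin}, this gives (1). It also gives $|G|\lesssim k_2^{1/2}\min(r,1/k_2)$, hence (2) for $j=2$. In particular, $|cG|\lesssim e^{-r/2}$ for $r\ge1$.

We turn to $F$. Let $\kappa=|k_1|\le\sqrt3$. Fix $K\ge5$ such that $|V_1|\le K^2/(2r^2)$, and let $r_*=K/\kappa$. There are three sectors to consider.

\smallskip\noindent{\bf Sector $1\le r\le r_*$.}
Write $F=r^{1/2}P(\tau)$ with $\tau=\log r$. Then
\[
P_{\tau\tau}+\tfrac34P=r^2\big(V_1+r^{-2}-k_1^2\big)P+r^{3/2}cG .
\]
By \eqref{Vprop}, both the coefficient and the source on the right are bounded in $L^1(d\tau)$ on this sector, uniformly in $\kappa$. So $P$ and $P_\tau$ are bounded, and
\[
|F|+r|F'|+r^2|F''|\lesssim r^{1/2}.
\]
If the channel is open, the first two derivatives of $a_1^\pm e^{\pm ik_1r}$ are $O(\kappa^{1/2})=O(r^{-1/2})$. Thus (2) and (3) hold here for $j=1$.

\smallskip\noindent{\bf Sector $r\ge r_*$, $E>1$.}
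We have $\kappa^{-1}\int_{r_*}^\infty|V_1|\lesssim1$ and $\int_{r_*}^\infty|cG|\lesssim\kappa^{1/2}$. Integrating \eqref{var} from $r_*$ gives
\[
|F'|+\kappa|F|\lesssim\kappa^{1/2}.
\]
Then $|(V\psi)_1|\lesssim\kappa^{-1/2}r^{-2}$. By \eqref{rem}, $|e_1'|+|e_1''|\lesssim\kappa^{-1/2}r^{-1}\lesssim r^{-1/2}$.

\smallskip\noindent{\bf Sector $r\ge r_*$, $E<1$.}
Here $\kappa^2+V_1\ge\kappa^2/2$ and $6r^{-2}\le\kappa^2/4$. So $b=\kappa^{-5/2}r^{-2}$ satisfies
\[
-b''+(\kappa^2+V_1)b\ge\tfrac14\kappa^{-1/2}r^{-2}\gtrsim|cG|,\qquad b(r_*)\gtrsim|F(r_*)| .
\]
The maximum principle gives $|F|\lesssim b\lesssim r^{1/2}$. By the equation, $|F''|\lesssim\kappa^{-1/2}r^{-2}$. Integrating from infinity, $|F'|\lesssim\kappa^{-1/2}r^{-1}\lesssim r^{-1/2}$.

\medskip
This proves (2) and (3) for $j=1$. It follows that $(V\psi)_2=V_2G+cF$ decays exponentially, uniformly in $E$. So \eqref{rem} gives (3) for $j=2$.

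Finally, let $\omega$ range over a compact subset of $\Omega$. Then \eqref{rem} and the last sector give $|e|+|e'|\lesssim r^{-1}$ for $r\ge1$, while $e$ and $e'$ are bounded for $r\le1$. This proves the last assertion of Proposition \ref{bounds}.\qed

\begin{thebibliography}{99}

\bibitem{Baa} J. Baacke, \emph{Fluctuations and stability of the 't Hooft--Polyakov monopole}, Z. Phys. C 53 (1992), 399--401.

\bibitem{Bog} E. B. Bogomolny, \emph{The stability of classical solutions}, Sov. J. Nucl. Phys. 24 (1976).

\bibitem{BO} J. Burzlaff, N. O'Murchadha, \emph{Global existence of time-dependent Yang--Mills--Higgs monopoles}, Comm. Math. Phys. 105 (1986), 85--98.

\bibitem{CDS} F. Cacciafesta, E. Danesi, \'E. S\'er\'e, \emph{Generalized Strichartz estimates for the massive Dirac equation with critical potentials}, arXiv preprint (October 2025).

\bibitem{CS} F. Cacciafesta, \'E. S\'er\'e, \emph{Local smoothing estimates for the massless Dirac--Coulomb equation in 2 and 3 dimensions}, J. Funct. Anal. 271 (2016).

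\bibitem{CSZ} F. Cacciafesta, \'E. S\'er\'e, J. Zhang, \emph{Asymptotic estimates for the wave functions of the Dirac--Coulomb operator and applications}, Comm. Partial Differential Equations 48 (2023).

\bibitem{FR} G. Fodor, I. R\'acz, \emph{Numerical investigation of highly excited magnetic monopoles in $SU(2)$ Yang--Mills--Higgs theory}, Phys. Rev. D 77 (2008); arXiv:hep-th/0609110.

\bibitem{FV} P. Forg\'acs, M. S. Volkov, \emph{Resonant excitations of the 't Hooft--Polyakov monopole}, Phys. Rev. Lett. 92 (2004); arXiv:hep-th/0311062.

\bibitem{GN} Z. Guo, K. Nakanishi, \emph{Small energy scattering for the Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014).

\bibitem{GS} Z. Guo, J. Shen, \emph{Scattering for the quadratic Klein--Gordon equations}, NoDEA Nonlinear Differential Equations Appl. 27 (2020).

\bibitem{GW} Z. Guo, Y. Wang, \emph{Improved Strichartz estimates for a class of dispersive equations in the radial case and their applications to nonlinear Schr\"odinger and wave equations}, J. Anal. Math. 124 (2014).

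\bibitem{tH} G. 't Hooft, \emph{Magnetic monopoles in unified gauge theories}, Nucl. Phys. B 79 (1974), 276--284.

\bibitem{JT} A. Jaffe, C. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, 1980.

\bibitem{Kos} R. Kosecki, \emph{The unit condition and global existence for a class of nonlinear Klein--Gordon equations}, J. Differential Equations 100 (1992).

\bibitem{LPPSS} J. L\"uhrmann, J. M. Palacios, F. Pusateri, W. Schlag, S. Shahshahani, \emph{Asymptotic stability of the degree-one vortex in the abelian Yang--Mills--Higgs model}, arXiv:2608.10610; companion papers arXiv:2608.10608 and arXiv:2608.10609.

\bibitem{MNNO} S. Machihara, M. Nakamura, K. Nakanishi, T. Ozawa, \emph{Endpoint Strichartz estimates and global solutions for the nonlinear Dirac equation}, J. Funct. Anal. 219 (2005).

\bibitem{New} R. G. Newton, \emph{Scattering Theory of Waves and Particles}, 2nd ed., Springer, 1982.

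\bibitem{Pol} A. M. Polyakov, \emph{Particle spectrum in quantum field theory}, JETP Lett. 20 (1974), 194--195.

\bibitem{PS} M. K. Prasad, C. M. Sommerfield, \emph{Exact classical solution for the 't Hooft monopole and the Julia--Zee dyon}, Phys. Rev. Lett. 35 (1975), 760--762.

\bibitem{Raw} J. H. Rawnsley, \emph{Spherically symmetric monopoles are smooth}, J. Phys. A 10 (1977).

\bibitem{RS} K. M. Russell, B. J. Schroers, \emph{On resonances and bound states of the 't Hooft--Polyakov monopole}, Phys. Rev. D 83 (2011); arXiv:1012.3438.

\bibitem{Sch} T. Schottdorf, \emph{Global existence without decay for quadratic Klein--Gordon equations}, arXiv preprint (2012).

\bibitem{Sha} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.

\bibitem{Stu} D. Stuart, \emph{The geodesic approximation for the Yang--Mills--Higgs equations}, Comm. Math. Phys. 166 (1994), 149--190.

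\bibitem{TFS} Yu. S. Tyupkin, V. A. Fateev, A. S. Shvarts, \emph{Particle-like solutions of the equations of gauge theories}, Theoret. and Math. Phys. 26 (1976).

\end{thebibliography}

\end{document}
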